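\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{ex}{Example}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\dv}{div}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Qb}{\overline{\QQ}}
\newcommand{\hh}{\hat{h}}
\newcommand{\hcrit}{\hat{h}_{\mathrm{crit}}}
\newcommand{\hmin}{h_{\min}}

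\begin{document}
\title[Uniform boundedness on projective space]{Uniform Boundedness for General Endomorphisms of Projective Space over Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be the function field of a curve in characteristic $0$, and let $\phi$ be a non-isotrivial endomorphism of $\PP^N$ over $K$ of degree $d\geq 2$. We show that if the critical height of $\phi$ is at least a fixed multiple of its minimal height, then its points of small canonical height and bounded degree lie on a hypersurface whose degree is bounded independently of $\phi$. From this we deduce the function field forms of the Morton--Silverman conjecture and of the dynamical Lang conjecture on a dense Zariski open subset of moduli space, in every dimension $N\geq 2$. The constants depend on $K$ only through its gonality. We also characterize the maps of critical height zero by the genus of their small points.
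\end{abstract}
\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $0$, and let $K$ be the function field of a smooth projective curve over $k$. The gonality $\gon(K)$ is the least value of $[K:k(t)]$ for $t\in K\setminus k$. Let $\phi$ be an endomorphism of $\PP^N$ of degree $d\geq 2$ defined over $K$, with canonical height $\hh_\phi$ and class $[\phi]$ in the moduli space $\cM_d^N$. We call $\phi$ isotrivial if $[\phi]\in\cM_d^N(k)$.

Our subject is the set of points whose canonical height is small compared with the resultant of $\phi$. For $N=1$ and a single place, Rumely \cite{Ru} studied how the resultant depends on the choice of coordinates. Jacobs \cite{Ja} showed that the normalized resultants of the iterates converge to the diagonal values of the Arakelov-Green's function. Summed over all places, the order of the resultant is a constant multiple of the height $h(\phi)$ of the coefficients of $\phi$. A global counterpart of the minimal resultant is therefore
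\[
\hmin(\phi)=\inf_{\gamma\in\PGL_{N+1}(\Kb)}h(\gamma^{-1}\circ\phi\circ\gamma)\ .
\]
Two central conjectures say that few points are small on this scale. Morton and Silverman \cite{MS} conjectured that the number of preperiodic points over a field of bounded degree is bounded independently of $\phi$. Silverman's dynamical Lang conjecture (\cite{ADS} Conjecture 4.98, for $N=1$) predicts that the height of a wandering point is at least a constant times the height of $\phi$ in moduli. Both were posed over number fields. Over function fields one must exclude isotrivial maps, and also isotrivial invariant subvarieties.

For a single non-isotrivial map, the small points of $\PP^N(K)$ are not Zariski dense. This is due to Benedetto \cite{Be} and Baker \cite{Ba2} for $N=1$, and to Chatzidakis--Hrushovski \cite{CH} and Gauthier--Vigny \cite{GV} in general. Bounds that are uniform in $\phi$ were obtained by Doyle and Poonen \cite{DP} for $z^d+c$, by Doyle and Faber \cite{DF} for further families on $\PP^1$, and by Looper \cite{Lo1} for polynomials in one variable under the $abcd$-conjecture. Ji and Xie \cite{JX} obtained uniform bounds by relating the genus and gonality of small curves in a family to bifurcation. Looper and Yap \cite{LY} proved the analogues of both conjectures for abelian varieties. For $N\geq 2$ we know of no earlier bound that holds on an open subset of $\cM_d^N$. Our first result gives one.

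\begin{thm}\label{thm:main}
Let $N,d\geq 2$. There is a dense Zariski open set $U\subseteq\cM_d^N$, defined over $\QQ$, with the following property. For every $D\geq1$ there are $\epsilon>0$, an integer $B$, and a dense open set $U_D\subseteq U$, depending only on $N,d,D$, such that whenever $\gon(K)\leq D$ and $\phi$ is a non-isotrivial map over $K$ with $[\phi]\in U$, the set
\[
S(\phi,D,\epsilon)=\{z\in\PP^N(\Kb)\ :\ [K(z):K]\leq D,\ \ \hh_\phi(z)\leq\epsilon\,\hmin(\phi)\}
\]
satisfies:
\begin{itemize}
\item[{[A]}] (Non-density) It lies on a hypersurface of degree at most $B$.
\item[{[B]}] (Finiteness) It has at most $B$ elements, unless $\phi(Z)\subseteq Z$ for some closed set $Z$ of degree at most $B$ and of pure dimension between $1$ and $N-1$.
\item[{[C]}] (Uniform Bounds) If $[\phi]\in U_D$, there is no such $Z$. In that case $\phi$ has at most $B$ preperiodic points of degree at most $D$ over $K$, and every other point of degree at most $D$ has $\hh_\phi(z)\geq\epsilon d^{-B}\hmin(\phi)$.
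\end{itemize}
\end{thm}

Theorem~\ref{thm:main} follows from a statement with no genericity hypothesis. Let $R_\phi$ be the ramification divisor of $\phi$. The \emph{critical height} $\hcrit(\phi)$ is the canonical height of $R_\phi$ (see Section~\ref{sect:divheights}).

\begin{thm}\label{thm:crit}
Let $N\geq1$, $d\geq2$, $D\geq 1$ and $\eta>0$. There are $\epsilon>0$ and $B$, depending only on $N,d,D,\eta$, such that if $\gon(K)\leq D$ and $\phi$ is a map over $K$ with
\[
\hcrit(\phi)\ \geq\ \eta\,\hmin(\phi)\ >\ 0\ ,
\]
then $S(\phi,D,\epsilon)$ lies on a hypersurface of degree at most $B$.
\end{thm}

The hypothesis holds on a dense open subset of $\cM_d^N$ by a height inequality of Gauthier, Taflin and Vigny \cite{GTV}. To pass from [A] to [C] we use Fakhruddin's theorem \cite{Fa} on generic endomorphisms. Our last result shows that the critical height measures exactly what the method detects. We write $g(L)$ for the genus of a function field $L$.

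\begin{thm}\label{thm:genus}
For an endomorphism $\phi$ of $\PP^N$ over $K$ of degree $d\geq2$, the following are equivalent.
\begin{enumerate}
\item $\hcrit(\phi)=0$.
\item There is a constant $c$ such that, for every $\epsilon>0$, the points $z\in\PP^N(\Kb)$ with $\hh_\phi(z)\leq\epsilon$ and $g(K(z))\leq c\,[K(z):K]$ are Zariski dense.
\end{enumerate}
If $\hcrit(\phi)>0$, then for every $D$ there is an $\epsilon>0$ such that the points with $\hh_\phi(z)\leq\epsilon$ and $\gon(K(z))\leq D$ are not Zariski dense.
\end{thm}

Growth of genus and gonality in the presence of bifurcation is the subject of \cite{JX}, and we claim no priority for the cases of Theorem~\ref{thm:genus} treated there.

We do not prove the conjectures for all $\phi$. Maps whose critical height is negligible compared with $\hmin$, such as Latt\`es maps, are not covered, and we do not count points on invariant subvarieties. The constants are ineffective.

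The proof uses the fact that a point over a function field can be differentiated. The polynomials of degree at most $n$ in the derivatives of the small points form a sheaf $\cA_n$. The action of $\phi$ on $\cA_n$ degenerates along a divisor, whose canonical height we call $\Lambda_n$. An interpolation determinant shows that $\Lambda_n$ is at most a constant times the rank of $\cA_n$. Multiplying sections shows that $\Lambda_n$ grows like $n\Lambda_1$ times the rank. Hence $\Lambda_1=0$. If the derivatives satisfy no linear relation, $\Lambda_1$ is the critical height. If they do satisfy one, the critical components missed by $\Lambda_1$ are tangent to the resulting distribution, and a first integral forces their heights to vanish.

Several ingredients are borrowed. The use of polynomials in derivatives goes back to Bogomolov \cite{Bo} and Vojta \cite{Vo}. The bases in Lemma~\ref{lem:basis} are those that Baker \cite{Ba1} and Looper \cite{Lo2} used to bound Arakelov-Green's functions from below. The first integral comes from the argument of Darboux and Jouanolou \cite{Jo}. Uniformity comes from an ultraproduct, in the spirit of \cite{BDHS,FG,LY}.

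\subsection{Outline of the Paper}
Section~\ref{sect:notation} fixes notation and constructs the limit field. Section~\ref{sect:interp} proves the interpolation inequality. In Section~\ref{sect:vanishing} we show that a dense set of points of height zero over the limit field forces the critical height to vanish. Theorems~\ref{thm:crit} and~\ref{thm:main} are deduced in Section~\ref{sect:uniform}, and Theorem~\ref{thm:genus} in Section~\ref{sect:genus}.

\section{Conventions and Notation}\label{sect:notation}

The letter $C$ denotes positive constants that depend only on $N$ and $d$. The homogeneous coordinates on $\PP^N$ are $X_0,\dots,X_N$.

\subsection{Heights}
For a place $v$ of a finite extension $L/K$ put $|x|_v=\exp(-\ord_v x)$. The symbol $\sum_v$ means $[L:K]^{-1}$ times the sum over the places of any $L$ over which the data are defined. We write $\|\cdot\|_v$ for the largest absolute value of the entries of a vector or of the coefficients of a polynomial. The height of a nonzero vector or polynomial is $h=\sum_v\log\|\cdot\|_v\geq0$, and $h(x)=h(1,x)$ for $x\in\Kb$. The height of an effective divisor on $\PP^N$ is the height of its equation. It is additive, by Gauss's lemma.

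\subsection{Resultants and Green's Functions}
Let $\Phi=(\Phi_0,\dots,\Phi_N)$ be a homogeneous lift of $\phi$ with one coefficient equal to $1$, so that $h(\phi)=\sum_v\log\|\Phi\|_v$. The order of the resultant at $v$ is
\[
r_v=(N+1)d^N\log\|\Phi\|_v-\log|\Res(\Phi)|_v\ \geq 0\ ,
\]
and $\sum_vr_v=(N+1)d^Nh(\phi)$. For a vector $x\neq0$ over any valued extension field, the quantity $\log\|\Phi(x)\|_v-d\log\|x\|_v$ lies between $\log\|\Phi\|_v-r_v$ and $\log\|\Phi\|_v$ (see \cite{KS}). Put $c_v=r_v+\log\|\Phi\|_v$. Then $G_v(x)=\lim d^{-m}\log\|\Phi^m(x)\|_v$ satisfies
\begin{equation}\label{eq:green}
G_v\circ\Phi=d\,G_v\ ,\qquad \big|G_v(x)-\log\|x\|_v\big|\leq c_v\ ,\qquad \sum_vc_v\leq C\,h(\phi)\ .
\end{equation}
If $x$ is a lift of $z\in\PP^N(\Kb)$, then $\hh(z)=\hh_\phi(z)=\sum_vG_v(x)$. In particular $|\hh(z)-h(z)|\leq Ch(\phi)$.

\subsection{Canonical Heights of Divisors}\label{sect:divheights}
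For an effective divisor $\Delta$ put $\hh(\Delta)=\lim d^{-Nm}h(\phi^m_*\Delta)$. This is the height of $\Delta$ for the canonical metric on $\cO(1)$; see \cite{Zh,Gu}, and \cite{In} for explicit estimates. It is additive, nonnegative and invariant under conjugation, and
\begin{equation}\label{eq:div}
\hh(\phi_*\Delta)=d^N\hh(\Delta)\ ,\qquad \hh(\phi^*\Delta)=\hh(\Delta)\ ,\qquad |\hh(\Delta)-h(\Delta)|\leq C\deg(\Delta)\,h(\phi)\ .
\end{equation}
The last estimate comes from (\ref{eq:green}), since changing a semipositive metric by at most $c_v$ changes the height of $\Delta$ by at most $N\deg(\Delta)\sum_vc_v$. Over $\Qb$ it holds with $h(\phi)+1$ in place of $h(\phi)$. Recall that $\deg\phi_*\Delta=d^{N-1}\deg\Delta$. We put $\hcrit(\phi)=\hh(R_\phi)$. The chain rule gives $\hcrit(\phi^m)=m\,\hcrit(\phi)$.

\subsection{Derivatives}
Choose $t\in K\setminus k$, and extend $\partial=d/dt$ to $\Kb$. It preserves every finite extension of $K$, and its kernel is $k$.

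\begin{lemma}\label{lem:deriv}
Let $L/K$ be finite and let $x\in L$. Then
\begin{enumerate}
\item[(A)] $h(\partial x)\leq 2[L:k(t)]\,h(x)$, and
\item[(B)] $h(\partial x)\leq 2h(x)+2h(t)+2g(L)/[L:K]$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume $x\notin k$. Let $P(t,x)=0$ be the irreducible relation over $k$. Its degree in $x$ is at most $[L:k(t)]=[L:K]h(t)$, and its degree in $t$ is at most $[L:K]h(x)$. Since $\partial x=-P_t/P_x$, we get $h(\partial x)\leq2[L:K]h(t)h(x)$, which is (A). For (B), the poles of $dx/dt$ come from poles of $dx$ and zeros of $dt$. These number at most $2[L:K]h(x)$ and $2g(L)-2+2[L:K]h(t)$, respectively.
\end{proof}

\subsection{The Limit Field}\label{sect:limit}
Let $K_\nu/k_\nu$, for $\nu=1,2,\dots$, be function fields as above, with derivations $\partial_\nu$, and let $H_\nu>0$ be real numbers. Fix a nonprincipal ultrafilter on the indices. Limits are taken along it, and ``for most $\nu$'' refers to it. For an element $x=(x_\nu)$ of the ultraproduct of the fields $\Kb_\nu$, put $h(x)=\lim h(x_\nu)/H_\nu$ and $\partial x=(\partial_\nu x_\nu)$. Define
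\[
\KK=\{x\ :\ h(\partial^ix)<\infty\textrm{ for all }i\geq0\}\ .
\]
This is a differential field. It is algebraically closed, because an element $x$ algebraic over $\KK$ has finite height and $\partial x\in\KK(x)$. Its field of constants $\mathbf{k}$ is the ultraproduct of the $k_\nu$.

An endomorphism $\phi$ of $\PP^N$ over $\KK$ is represented by a sequence $(\phi_\nu)$. The height and canonical height of a point or divisor over $\KK$ are defined by dividing by $H_\nu$ and taking the limit. The properties in (\ref{eq:div}) pass to the limit.

\section{An Interpolation Inequality}\label{sect:interp}

In this section $\phi$ is an endomorphism over $\Kb$, for a single function field $K$. We bound the height of the divisor on which a matrix of forms degenerates. The point of the estimate is that it is only logarithmic in the degree of the entries.

\begin{thm}\label{thm:interp}
Let $m\geq1$ and $a=(N+1)d^m$. Let $A$ be a $\rho\times\rho$ matrix of forms of degree $b\leq d^m$ over $\Kb$, with $\det A\neq0$. Let $T$ be a set of pairs $(x,u)$ of nonzero vectors $x\in\Kb^{N+1}$, $u\in\Kb^{\rho}$. Suppose that no nonzero row $p$ of $\rho$ forms of degree $a+b$ satisfies $p(x)u=0$ for all $(x,u)\in T$, and that each pair in $T$ satisfies
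\[
\hh([x])\leq\epsilon\ ,\qquad \sum_v\max\big(\log\|u\|_v,\ \log\|A(x)u\|_v-b\,G_v(x)\big)\leq E\ .
\]
Then
\[
\hh(\dv\det A)\ \leq\ C\rho\,\big(m\,h(\phi)+E+d^m\epsilon\big)\ .
\]
\end{thm}

\subsection{Preparatory Results}

\begin{lemma}\label{lem:basis}
For each $n\geq1$, the forms of degree $n$ have a basis $\cB_n$ such that, for all $\beta\in\cB_n$, all $v$, and all $x\neq0$ over a valued extension field,
\[
\log|\beta(x)|_v\leq n\,G_v(x)+C(1+\log n)\,c_v\ .
\]
\end{lemma}
\begin{proof}
The ideal $(\Phi_0,\dots,\Phi_N)$ contains every form of degree greater than $(N+1)(d-1)$. So the monomials of degree at most $(N+1)(d-1)$ generate the polynomial ring as a module over $\Kb[\Phi_0,\dots,\Phi_N]$. Iterating, the forms of degree $n$ are spanned by products $\prod_{i=0}^{l}\mu_i\circ\Phi^i$ of degree $n$, where the $\mu_i$ are such monomials and $d^l\leq n$. By (\ref{eq:green}),
\[
\log|\mu_i(\Phi^i(x))|_v\leq\deg(\mu_i)\,\big(d^iG_v(x)+c_v\big)\ .
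\]
Sum over $i$, and choose a basis among these products.
\end{proof}

\subsection{Proof of the Inequality}

\begin{proof}[Proof of Theorem~\ref{thm:interp}]
Put $M=d^{Nm}$, and let $w=(w_0,\dots,w_N)$ be indeterminates. The fiber $\phi^{-m}([w])$ consists of $M$ distinct points. Choose lifts $\xi_1,\dots,\xi_M$ of them with $\Phi^m(\xi_l)=w$. The fiber is a complete intersection of $N$ hypersurfaces of degree $d^m$, so it imposes independent conditions on forms of any degree at least $N(d^m-1)$. Hence there are $\beta_1,\dots,\beta_M\in\cB_a$ with
\[
\Theta=\det\big(\beta_i(\xi_l)\big)\neq0\ .
\]
The rows of $\rho$ forms of degree $a+b$ make up a space of dimension $s\leq C\rho M$. It has a basis consisting of the rows $\beta\mathbf{e}_\alpha$, where $\beta\in\cB_{a+b}$ and $\mathbf{e}_\alpha$ is a standard unit row. Let $A_\alpha$ be the rows of $A$, and let $\Gamma$ be the $\rho M\times s$ matrix expressing the rows $\beta_iA_\alpha$ in this basis. Let $\gamma_v$ be the logarithm of the largest $v$-adic absolute value of a maximal minor of $\Gamma$. We estimate $\sum_v\gamma_v$ from both sides.

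\emph{Lower bound.} Extend $|\cdot|_v$ to the field of rational functions in $w$ by the Gauss norm, and then to an algebraic closure. Then $G_v(\xi_l)=d^{-m}G_v(w)\leq d^{-m}c_v$. By Lemma~\ref{lem:basis}, $\log|\beta(\xi_l)|_v\leq Cmc_v$ for $\beta\in\cB_{a+b}$. Evaluating the rows $\beta_iA_\alpha$ at $\xi_1,\dots,\xi_M$ gives a square matrix of size $\rho M$, with determinant $\pm\Theta^\rho\prod_l\det A(\xi_l)$. This matrix is the product of $\Gamma$ with a matrix whose nonzero entries are values $\beta(\xi_l)$. The Cauchy--Binet formula gives
\begin{equation}\label{eq:cb}
\rho\log|\Theta|_v+\sum_l\log|\det A(\xi_l)|_v\ \leq\ \gamma_v+C\rho Mm\,c_v\ .
\end{equation}

The $\xi_l$ are integral over $\Kb[w]$, and the Galois group permutes them up to $d^m$-th roots of unity. Since $d^m$ divides $a$, the element $\Theta^2$ is a nonzero polynomial in $w$. Therefore $\sum_v\log|\Theta|_v=\frac12h(\Theta^2)\geq0$. Similarly, $\prod_l\det A(\xi_l)^{d^m}$ is, up to sign, the norm of $\det A$ under the finite map $\Phi^m$. This norm is an equation for $d^m\phi^m_*(\dv\det A)$. By (\ref{eq:div}) and the bound $\deg\det A\leq\rho d^m$,
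\[
\sum_v\sum_l\log|\det A(\xi_l)|_v=h\big(\phi^m_*\dv\det A\big)\geq M\,\hh(\dv\det A)-C\rho M\,h(\phi)\ .
\]
Summing (\ref{eq:cb}) over $v$, we obtain
\begin{equation}\label{eq:lower}
\sum_v\gamma_v\ \geq\ M\,\hh(\dv\det A)-C\rho Mm\,h(\phi)\ .
\end{equation}

\emph{Upper bound.} By hypothesis there are pairs $(x_1,u_1),\dots,(x_s,u_s)\in T$ such that the matrix with entries $\beta(x_l)\mathbf{e}_\alpha u_l$ has determinant $\Xi\neq0$. Take a maximal minor of $\Gamma$, and replace the $\rho M$ basis elements that index its columns by the rows $\beta_iA_\alpha$. This multiplies $\Xi$ by that minor, up to sign. In the new matrix, every entry belonging to the pair $(x_l,u_l)$ is either $\beta(x_l)\mathbf{e}_\alpha u_l$ or $\beta_i(x_l)A_\alpha(x_l)u_l$. By Lemma~\ref{lem:basis} and the ultrametric inequality,
\[
\gamma_v+\log|\Xi|_v\leq\sum_{l=1}^s\Big((a+b)G_v(x_l)+Cmc_v+\max\big(\log\|u_l\|_v,\ \log\|A(x_l)u_l\|_v-bG_v(x_l)\big)\Big)\ .
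\]
Sum over $v$ and apply the product formula to $\Xi$. This gives $\sum_v\gamma_v\leq s\big((a+b)\epsilon+Cm\,h(\phi)+E\big)$. Comparing with (\ref{eq:lower}) and dividing by $M$ proves the theorem.
\end{proof}

\section{Vanishing of the Critical Height}\label{sect:vanishing}

In this section we work over the field $\KK$ of Section~\ref{sect:limit}. Put $X=\PP^N_\KK$ and $y_i=X_i/X_0$.

\begin{thm}\label{thm:limit}
Let $\phi$ be an endomorphism of $X$ of degree $d\geq2$. Let $\Sigma\subseteq X(\KK)$ be a Zariski dense set with $\phi(\Sigma)\subseteq\Sigma$, on which $\hh$ vanishes. Suppose that the heights $h(\partial(y_i(z)))$ are bounded as $z$ ranges over the points of $\Sigma$ with $X_0\neq0$. Then $\hh(R_\phi)=0$.
\end{thm}

The proof is completed in Section~\ref{sect:prooflimit}. We are free to replace $\phi$ by an iterate.

\subsection{The Sheaves $\cA_n$}
Let $\FF=\KK(y_1,\dots,y_N)$ and $\FF[Y]=\FF[Y_1,\dots,Y_N]$. Let $\delta:\FF\to\FF[Y]$ be the derivation that extends $\partial$ and sends $y_i$ to $Y_i$. We evaluate $\Psi\in\FF[Y]$ at $z\in X(\KK)$ by substituting $y_i(z)$ for $y_i$ and $\partial(y_i(z))$ for $Y_i$. This makes sense off a hypersurface, and $(\delta f)(z)=\partial(f(z))$ for $f\in\FF$.

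Define a ring endomorphism $\sigma$ of $\FF[Y]$ by $\sigma f=f\circ\phi$ and $\sigma Y_i=\delta(\sigma y_i)$. Then $\sigma\delta=\delta\sigma$, and $(\sigma\Psi)(z)=\Psi(\phi(z))$ off a hypersurface. Since $\phi$ is separable, $1,\sigma Y_1,\dots,\sigma Y_N$ span the same $\FF$-space as $1,Y_1,\dots,Y_N$. In particular $\FF[Y]$ is finite over $\sigma(\FF[Y])$.

\begin{lemma}\label{lem:prime}
After replacing $\phi$ by an iterate, there is a prime ideal $\fp\subset\FF[Y]$ with $\sigma^{-1}\fp=\fp$ and the following property. Given $\Psi\notin\fp$, finitely many elements of $\fp$, and a hypersurface, there is a point of $\Sigma$ off the hypersurface at which the given elements of $\fp$ vanish and $\Psi$ does not.
\end{lemma}
\begin{proof}
Let $I$ consist of the elements that vanish at all points of $\Sigma$ off some hypersurface. It is a proper radical ideal, and $\sigma I\subseteq I$. By finiteness, the map $\fp\mapsto\sigma^{-1}\fp$ preserves the dimension of $\FF[Y]/\fp$. So it sends the finite set of minimal primes of $I$ of largest dimension into itself. Let $\fp$ be a periodic element of this set. Choose $\Psi_0\notin\fp$ with $\Psi_0\fp\subseteq I$. Since $\Psi\Psi_0\notin I$, there are points of $\Sigma$ off any hypersurface at which $\Psi\Psi_0\neq0$. Enlarging the hypersurface if necessary, the given elements of $\fp$ vanish at such a point.
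\end{proof}

From now on $\delta$ takes values in the domain $\cA=\FF[Y]/\fp$, on which $\sigma$ acts. Let $\kappa$ be the dimension of $\cA$. Let $\cA_1$ be the $\cO_X$-submodule of the constant sheaf $\cA$ generated by $1$ and $\delta\cO_X$. Let $\cA_n$ be generated by the products of $n$ local sections of $\cA_1$. On each standard affine chart, $\cA_n$ is generated by the monomials of degree at most $n$ in the derivatives of the coordinates. So it is coherent and torsion free, and its stalk at a prime divisor $\Delta$ is free over the discrete valuation ring $\cO_\Delta$. Its rank $\rho_n$ is $O(n^\kappa)$.

The map $\sigma^j$ induces a homomorphism $\phi^{j*}\cA_n\to\cA_n$. At the generic point this is surjective, and hence bijective. Let $\ell_\Delta(n,j)$ be the length of its cokernel at $\Delta$, and put
\[
R_{n,j}=\sum_\Delta\ell_\Delta(n,j)\,\Delta\ ,\qquad \Lambda_n=\hh(R_{n,1})\ .
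\]
Determinants are multiplicative, so $R_{n,j}=\sum_{i<j}\phi^{i*}R_{n,1}$. By (\ref{eq:div}),
\begin{equation}\label{eq:linear}
\hh(R_{n,j})=j\,\Lambda_n\ .
\end{equation}

\begin{lemma}\label{lem:cyclic}
If $\phi^j$ has ramification index $e$ along $\Delta$, then the cokernel of $\phi^{j*}\cA_1\to\cA_1$ at $\Delta$ is cyclic of length at most $e-1$.
\end{lemma}
\begin{proof}
Modulo $\cO_X$, the derivation $\delta$ is $\KK$-linear. It thus induces a surjection $\Omega_{X/\KK}\to\cA_1/\cO_X$ compatible with $\sigma$. So our cokernel is a quotient of the cokernel of $\phi^{j*}\Omega_{X/\KK}\to\Omega_{X/\KK}$. In characteristic $0$ the latter is cyclic of length $e-1$ at $\Delta$.
\end{proof}

\subsection{Two Estimates for $\Lambda_n$}

\begin{prop}\label{prop:upper}
For every $n$ we have $\Lambda_n\leq C\rho_n\,h(\phi)$.
\end{prop}
\begin{proof}
Fix $n$ and put $\rho=\rho_n$. Choose monomials $u_1=1,u_2,\dots,u_\rho$ in the $Y_i$, of degree at most $n$, that form a basis of the generic fiber of $\cA_n$. Write $u$ for the column they form. The quotient rule shows that $X_0^2Y_i$ is a global section of $\cA_1(2)$. So the $X_0^{2n}u_\alpha$ are global sections of $\cA_n(2n)$, and they define an injection $\cO(-2n)^\rho\to\cA_n$. Let $Z$ be the divisor of its determinant, and let $Q$ be a nonzero form that annihilates its cokernel.

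Write $\Phi^j_0$ for the $0$-th component of $\Phi^j$. The pullbacks $(\Phi_0^j)^{2n}\sigma^ju_\alpha$ are global sections of $\cA_n(2nd^j)$. Hence there is a matrix $A_j$ of forms of degree $b=2n(d^j-1)+\deg Q$ such that
\begin{equation}\label{eq:Aj}
A_j\,u=Q\,\big(\Phi_0^j/X_0\big)^{2n}\,\sigma^ju\ .
\end{equation}
Taking determinants gives $\dv\det A_j=\rho\dv Q+\phi^{j*}Z+R_{n,j}-Z$. By (\ref{eq:div}) and (\ref{eq:linear}),
\[
\hh(\dv\det A_j)\geq j\Lambda_n\ .
\]
Put $m=j+m_0$, where $m_0$ is fixed with $d^{m_0}\geq2n+\deg Q$. Then $b\leq d^m$.

Let $\Sigma_j$ be the set of points of $\Sigma$ at which $X_0\Phi^j_0\neq0$ and at which (\ref{eq:Aj}) holds with $\sigma^ju$ evaluated as $u(\phi^j(z))$. The $u_\alpha$ are linearly independent over $\FF$. So by Lemma~\ref{lem:prime}, no nonzero row $p$ of forms of degree $a+b$ satisfies $p(x)u(z)=0$ for all $z=[x]\in\Sigma_j$. Finitely many points of $\Sigma_j$ already have this property. As it amounts to the nonvanishing of a determinant, their representatives over $\Kb_\nu$ have it for most $\nu$.

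We now estimate the quantity $E$ of Theorem~\ref{thm:interp} for these representatives. For a form $P$ and $z=[x]$, write $|P|^*_v(z)=|P(x)|_v\exp(-\deg(P)G_v(x))$. By (\ref{eq:Aj}),
\[
\exp(-bG_v(x))\,\|A_j(x)u(z)\|_v=|Q|^*_v(z)\left(\frac{|X_0|^*_v(\phi^j(z))}{|X_0|^*_v(z)}\right)^{2n}\|u(\phi^j(z))\|_v\ .
\]
Consider $\lim H_\nu^{-1}\sum_v\log^+$ of each factor on the right, and of $\|u(z)\|_v$. Each is bounded independently of $j$ and $z$:
\begin{itemize}
\item[-] For $|Q|^*_v(z)$ and $|X_0|^*_v(\phi^j(z))$, this follows from (\ref{eq:green}).
\item[-] For $1/|X_0|^*_v(z)$, use $\log|X_0|^*_v(z)\leq c_v$ and $\sum_v\log|X_0|^*_v(z)=-\hh(z)$.
\item[-] For $\|u(z)\|_v$ and $\|u(\phi^j(z))\|_v$, use the bound on the heights of the derivatives, since $z$ and $\phi^j(z)$ both lie in $\Sigma$.
\end{itemize}
So Theorem~\ref{thm:interp} applies for most $\nu$, with $E=E_0H_\nu$ for a constant $E_0$ independent of $j$, and with $\lim\epsilon/H_\nu=0$. Dividing by $H_\nu$ and passing to the limit gives
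\[
j\Lambda_n\leq C\rho\,\big((j+m_0)h(\phi)+E_0\big)\ .
\]
Divide by $j$ and let $j\to\infty$.
\end{proof}

\begin{prop}\label{prop:lower}
For every $n$ we have $\Lambda_{2n}\geq n\binom{n+\kappa}{\kappa}\Lambda_1$.
\end{prop}
\begin{proof}
Put $\cA_0=\cO_X$. Then $\mathcal{S}=\bigoplus_{n\geq0}\cA_n$ is a sheaf of graded domains, generated in degree one, whose generic fiber has dimension $\kappa+1$. As the characteristic is $0$, there is a hypersurface $W\subset X$ off which the fibers of $\mathcal{S}$ are geometrically reduced and of pure dimension $\kappa+1$.

Fix $j$, and let $\Delta$ be a prime divisor with $\phi^j(\Delta)\not\subseteq W$. Let $\varpi$ be a uniformizer of $\cO_\Delta$, and let $\mathcal{S}'$ be the stalk of $\phi^{j*}\mathcal{S}$ at $\Delta$. Then $\mathcal{S}'/\varpi$ is reduced of pure dimension $\kappa+1$. Put $\ell=\ell_\Delta(1,j)$. By Lemma~\ref{lem:cyclic} and the theory of elementary divisors, some $\psi\in\mathcal{S}'_1\setminus\varpi\mathcal{S}'_1$ maps into $\varpi^\ell\cA_{1,\Delta}$.

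Since $\mathcal{S}'/\varpi$ is reduced, $\psi$ lies outside one of its minimal primes. The quotient by that prime is a graded domain of dimension $\kappa+1$ generated in degree one, so its part of degree $n$ has dimension at least $\binom{n+\kappa}{\kappa}$. Hence there are $\binom{n+\kappa}{\kappa}$ elements $f_i\in\mathcal{S}'_n$ for which the products $\psi^nf_i$ are linearly independent modulo $\varpi$. These products extend to a basis of $\mathcal{S}'_{2n}$, and each of them maps into $\varpi^{n\ell}\cA_{2n,\Delta}$. Therefore
\[
\ell_\Delta(2n,j)\ \geq\ n\binom{n+\kappa}{\kappa}\,\ell_\Delta(1,j)\ .
\]
By Lemma~\ref{lem:cyclic}, the divisors with $\phi^j(\Delta)\subseteq W$ contribute at most $\hh(\phi^{j*}W)=\hh(W)$ to $\hh(R_{1,j})$. So (\ref{eq:linear}) gives $j\Lambda_{2n}\geq n\binom{n+\kappa}{\kappa}\big(j\Lambda_1-\hh(W)\big)$. Divide by $j$ and let $j\to\infty$.
\end{proof}

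Since $\rho_{2n}=O(n^\kappa)$, the two propositions together give
\begin{equation}\label{eq:zero}
\Lambda_1=0\ .
\end{equation}

\subsection{Tangent Divisors}
A prime divisor $\Delta$ with uniformizer $\varpi$ will be called \emph{tangent} if $\delta\varpi\in\varpi\cA_{1,\Delta}$. This does not depend on the choice of $\varpi$.

\begin{lemma}\label{lem:tangent}
If $\hh(R_\phi)>0$, there is an infinite set $\cD$ of tangent divisors of positive canonical height that contains every component of the preimage of each of its members.
\end{lemma}
\begin{proof}
Let $\Delta_0$ be a component of $R_\phi$ with $\hh(\Delta_0)>0$, and put $\Delta_1=\phi(\Delta_0)$. Let $\varpi_0,\varpi_1$ be uniformizers. By (\ref{eq:zero}), $\Delta_0$ does not occur in $R_{1,1}$, so $\phi^*\cA_1\to\cA_1$ is an isomorphism at $\Delta_0$. As $\varpi_0^2$ divides $\sigma\varpi_1$, the element $\sigma(\delta\varpi_1)=\delta(\sigma\varpi_1)$ lies in $\varpi_0\cA_{1,\Delta_0}$. Hence the coordinates of $\delta\varpi_1$ in a basis of $\cA_{1,\Delta_1}$ are nonunits. That is, $\Delta_1$ is tangent.

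Next, suppose that $\phi(\Delta)$ is tangent, with uniformizer $\varpi'$. Write $\sigma\varpi'=f\varpi^e$, where $f$ is a unit at $\Delta$. Then
\[
e\,\frac{\delta\varpi}{\varpi}=\sigma\Big(\frac{\delta\varpi'}{\varpi'}\Big)-\frac{\delta f}{f}\ \in\ \cA_{1,\Delta}\ ,
\]
so $\Delta$ is tangent.

Let $\cD$ consist of the components of the divisors $\phi^{i*}\Delta_1$ for $i\geq0$. They are tangent, and have positive height by (\ref{eq:div}). The divisors $\phi^{i*}\Delta_1$ have constant height and unbounded degree. So the ratio of height to degree is not bounded away from $0$ on $\cD$, and $\cD$ is infinite.
\end{proof}

\begin{lemma}\label{lem:darboux}
Let $\cD$ be as in Lemma~\ref{lem:tangent}. There is an $f\in\FF\setminus\KK$ with $\delta f=0$ whose divisor is supported on $\cD$.
\end{lemma}
\begin{proof}
Fix an equation for each member of $\cD$, and let $\Pi\subset\FF^\times$ be the group of monomials of degree zero in these equations. It is free abelian of infinite rank. For $f\in\Pi$, the element $\delta f/f$ lies in $V=\bigcap_\Delta\cA_{1,\Delta}$, where the intersection is over all prime divisors. This is the space of global sections of the double dual of $\cA_1$, so it has finite dimension over $\KK$.

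For each $\FF$-linear form $\lambda$ on the generic fiber of $\cA_1$ with $\lambda(1)=0$, the map $\theta_\lambda=\lambda\circ\delta$ is a derivation of $\FF$. The common kernel of these derivations is $\FF_0=\{f\in\FF:\delta f\in\FF\}$. This field contains $\KK$ and is algebraically closed in $\FF$.

We claim that $\Pi\cap\FF_0\neq\{1\}$. Suppose otherwise. By \cite{Ro} Proposition 4, if $a_i\in\FF_0$ are linearly independent over $\QQ$ and $\sum a_i\,df_i/f_i=0$ in $\Omega_{\FF/\FF_0}$, then every $f_i$ is algebraic over $\FF_0$. It follows that the map
\[
\FF_0\otimes_{\mathbb{Z}}\Pi\to\Omega_{\FF/\FF_0}\ ,\qquad a\otimes f\mapsto a\,df/f\ ,
\]
is injective. The map $\KK\otimes_{\mathbb{Z}}\Pi\to V$ sending $a\otimes f$ to $a\,\delta f/f$ has a kernel of infinite dimension. A basis of this kernel gives infinitely many closed forms $\omega_i\in\Omega_{\FF/\FF_0}$ that are linearly independent over $\FF_0$ and satisfy $\omega_i(\theta_\lambda)=0$ for all $\lambda$. By Cartan's formula, their Lie derivatives along each $\theta_\lambda$ vanish. As $\Omega_{\FF/\FF_0}$ has finite dimension over $\FF$, there is a relation $\sum f_i\omega_i=0$ with $f_i\in\FF$. Take one with as few terms as possible and with one coefficient equal to $1$. Lie differentiation gives the shorter relations $\sum\theta_\lambda(f_i)\omega_i=0$. So all the $f_i$ lie in $\FF_0$, a contradiction.

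Take $f_0\neq1$ in $\Pi\cap\FF_0$. Then $\delta f_0/f_0\in V\cap\FF$. The space $V\cap\FF$ has finite dimension and is stable under $\sigma$, while $\sigma$ multiplies the degree of a polar divisor by $d$. So $V\cap\FF=\KK$, and $\delta f_0/f_0$ is fixed by $\sigma$. Therefore $f=\sigma f_0/f_0$ satisfies $\delta f=0$. Its divisor is supported on $\cD$. It is not in $\KK$, since the polar divisors of $\sigma f_0$ and $f_0$ have different degrees.
\end{proof}

\begin{lemma}\label{lem:constant}
Let $\FF_1=\{f\in\FF:\delta f=0\}$. If $\Delta$ is a prime divisor and $\ord_\Delta$ is nontrivial on $\FF_1$, then $\hh(\Delta)=0$.
\end{lemma}
\begin{proof}
Applying $\delta$ to a shortest linear relation shows that $\FF_1$ and $\KK$ are linearly disjoint over $\mathbf{k}$. So a transcendence basis $f_1,\dots,f_q$ of $\FF_1/\mathbf{k}$ is finite, and $\pi=(f_1,\dots,f_q)$ is a dominant rational map $X\dashrightarrow\mathbb{A}^q_\KK$. Write $f_i=P_i/P_0$ with forms of a common degree.

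The field $\FF_1$ contains $\sigma^i\FF_1$ and is algebraic over it. Hence $\ord_\Delta$ is nontrivial on $\sigma^i\FF_1$. This says that the valuation attached to $\Delta_i=\phi^i(\Delta)$ is nontrivial on $\FF_1$, and therefore on $\mathbf{k}(f_1,\dots,f_q)$.

Suppose that $\hh(\Delta)>0$. By (\ref{eq:div}),
\begin{equation}\label{eq:growth}
\hh(\Delta_i)/\deg\Delta_i=d^i\,\hh(\Delta)/\deg\Delta\ \longrightarrow\ \infty\ .
\end{equation}
So the $\Delta_i$ are distinct. For large $i$, then, $P_0$ is nonzero and $\pi$ is smooth at the generic point of $\Delta_i$. In particular $\dim\pi(\Delta_i)\geq q-1$. By nontriviality of the valuation, some irreducible polynomial $\Psi_i$ with coefficients in $\mathbf{k}$ vanishes on $\pi(\Delta_i)$. It remains irreducible over $\KK$, so it is the equation of the closure of $\pi(\Delta_i)$. B\'ezout's theorem gives $\deg\Psi_i\leq(\deg P_0)^{N-1}\deg\Delta_i$.

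The equation of $\Delta_i$ divides the nonzero form $P_0^{\deg\Psi_i}\Psi_i(f_1,\dots,f_q)$. Since the coefficients of $\Psi_i$ are constants, this form has height at most $\deg(\Psi_i)\,h(P_0,\dots,P_q)$. So $h(\Delta_i)/\deg\Delta_i$ is bounded. By (\ref{eq:div}), so is $\hh(\Delta_i)/\deg\Delta_i$, which contradicts (\ref{eq:growth}).
\end{proof}

\subsection{Proof of Vanishing}\label{sect:prooflimit}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
Suppose that $\hh(R_\phi)>0$. Lemmas~\ref{lem:tangent} and~\ref{lem:darboux} give a function $f\in\FF_1$ that vanishes along a prime divisor of positive canonical height. This contradicts Lemma~\ref{lem:constant}.
\end{proof}

\section{Uniform Bounds}\label{sect:uniform}

\subsection{Maps of Large Critical Height}

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
Suppose the theorem fails. Then for each $\nu$ there are a field $K_\nu$ of gonality at most $D$ and a map $\phi_\nu$ over $K_\nu$, with $H_\nu:=\hmin(\phi_\nu)>0$ and $\hcrit(\phi_\nu)\geq\eta H_\nu$, such that $S_\nu=S(\phi_\nu,D,1/\nu)$ lies on no hypersurface of degree at most $\nu$. Choose $t\in K_\nu$ with $[K_\nu:k_\nu(t)]\leq D$, and put $\partial_\nu=d/dt$.

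For $\nu>N$, the set $S_\nu$ contains $N+2$ points in general position. Change coordinates so that they become the standard frame. Then $\phi_\nu$ is defined over a field $K_\nu'\supseteq K_\nu$ of degree at most $D^{N+3}$ over $k_\nu(t)$. We claim that now $h(\phi_\nu)\leq CH_\nu$. Indeed, choose a conjugate of height at most $2H_\nu$. In its coordinates the $N+2$ points have height at most $CH_\nu$, by (\ref{eq:green}). The same bound then holds for the projective transformation that carries them to the standard frame, and the claim follows.

By Lemma~\ref{lem:deriv}(A), $\phi=(\phi_\nu)$ is defined over the limit field $\KK$. Let $\Sigma$ consist of the points $z=(z_\nu)$ with $[K'_\nu(z_\nu):K'_\nu]\leq D$ and $\lim\hh(z_\nu)/H_\nu=0$. Then $\phi(\Sigma)\subseteq\Sigma$, and $h(z)\leq Ch(\phi)$ on $\Sigma$. By Lemma~\ref{lem:deriv}(A) again, $\Sigma\subseteq\PP^N(\KK)$ and the derivatives of the affine coordinates have bounded height on $\Sigma$. Given a nonzero form $P=(P_\nu)$, for most $\nu$ we can choose $z_\nu\in S_\nu$ with $P_\nu(z_\nu)\neq0$. So $\Sigma$ is Zariski dense. Theorem~\ref{thm:limit} gives $\hh(R_\phi)=0$, whereas $\hh(R_\phi)\geq\eta$.
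\end{proof}

\subsection{General Maps}
Let $\End_d^N$ be the variety of endomorphisms of degree $d$. Its geometric quotient $\cM_d^N$ is an affine variety over $\QQ$ \cite{Le}. Fix an affine embedding, and let $h_\cM$ be the corresponding height. The coordinates of $[\phi]$ are regular functions of $\phi$, so over a function field $h_\cM([\phi])$ is at most a constant times $\hmin(\phi)$. In particular $\hmin(\phi)>0$ when $\phi$ is not isotrivial. We use the following two results, for $N,d\geq2$.

\begin{itemize}
\item[-] (Gauthier--Taflin--Vigny \cite{GTV}) There are a dense Zariski open set $U\subseteq\cM_d^N$ and constants $C_1,C_2$ such that $h_\cM([\phi])\leq C_1\hcrit(\phi)+C_2$ for all $[\phi]\in U(\Qb)$.
\item[-] (Fakhruddin \cite{Fa}) In characteristic $0$, the generic endomorphism of $\PP^N$ of degree $d$ has no preperiodic subvariety $Z$ with $0<\dim Z<N$.
\end{itemize}

Since heights are Galois invariant, we may take $U$ to be defined over $\QQ$. We need the first result over function fields, with a constant that does not depend on the field.

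\begin{prop}\label{prop:transfer}
There is an $\eta=\eta(N,d)>0$ such that $\hcrit(\phi)\geq\eta\,\hmin(\phi)$ for every $K$ and every $\phi$ over $K$ with $[\phi]\in U$.
\end{prop}
\begin{proof}
By Noetherian induction, $U$ is a finite union of affine locally closed subvarieties over $\Qb$, each of which is the image under a finite morphism of a locally closed subvariety of $\End_d^N$ on which some coefficient does not vanish. Let $Z\subset\End_d^N$ be one of these. The ratios of the coefficients of $\psi\in Z$ are integral over the coordinate ring of the image, so $h(\psi)$ is bounded by an affine function of $h_\cM([\psi])$. Thus there are constants $C_3,C_4>0$ with
\[
h(\psi)\leq C_3\hcrit(\psi)+C_4\qquad\textrm{for }\psi\in Z(\Qb)\ .
\]
Put $h_m(\psi)=d^{-Nm}h(\psi^m_*R_\psi)$. By (\ref{eq:div}), the difference $|h_m(\psi)-\hcrit(\psi)|$ is at most $Cd^{-m}(h(\psi)+1)$ over $\Qb$, and at most $Cd^{-m}h(\psi)$ over a function field. Fix $m$ with $C_3Cd^{-m}\leq\frac14$. Then
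\begin{equation}\label{eq:weil}
\tfrac34h(\psi)\leq C_3h_m(\psi)+O(1)\qquad\textrm{on }Z(\Qb)\ .
\end{equation}

Both $\psi$ and $\psi^m_*R_\psi$ are given by morphisms from $Z$ to projective spaces. For $\psi\in Z(\Kb)$, their heights are the normalized degrees of two maps from a curve. Spread out and specialize the curve to $\Qb$, preserving these degrees and the condition $\psi\in Z$. Apply (\ref{eq:weil}) at points of the curve whose height tends to infinity, and divide by that height. This gives $\frac34h(\psi)\leq C_3h_m(\psi)$ for $\psi\in Z(\Kb)$, and hence $h(\psi)\leq2C_3\hcrit(\psi)$. Every $\phi$ with $[\phi]\in U$ is conjugate over $\Kb$ to a point of one of the finitely many $Z$, so the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part [A] follows from Theorem~\ref{thm:crit} and Proposition~\ref{prop:transfer}. Parts [A] and [B] remain true when $\epsilon$ is decreased and $B$ is increased, so we may find constants for them separately.

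Let $\mathcal{Z}_b\subseteq\End_d^N$ be the set of maps that have a closed set $Z$ as in [B] of degree at most $b$. Using Chow varieties, one sees that $\mathcal{Z}_b$ is constructible and defined over $\QQ$. If [B] fails for all $\epsilon$ and $B$, there are admissible $K_\nu$ and $\phi_\nu\notin\mathcal{Z}_\nu$ with $\#S(\phi_\nu,D,1/\nu)>\nu$. Over the ultraproduct of the fields $\Kb_\nu$, consider the points $(z_\nu)$ with $[K_\nu(z_\nu):K_\nu]\leq D$ and $\lim\hh(z_\nu)/\hmin(\phi_\nu)=0$. They form an infinite set, which $\phi=(\phi_\nu)$ maps into itself. By [A], this set lies on a hypersurface. Let $Z$ be the union of the components of largest dimension of its Zariski closure. Then $0<\dim Z<N$, and $\phi(Z)\subseteq Z$ because $\phi$ is finite. So $\phi\in\mathcal{Z}_b$ for some $b$, and hence $\phi_\nu\in\mathcal{Z}_b$ for most $\nu$. This is a contradiction, and [B] follows.

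By Fakhruddin's theorem, $\mathcal{Z}_B$ does not contain the generic point of $\End_d^N$. As it is invariant under conjugation, its image in $\cM_d^N$ is not dense. Let $U_D$ be the complement in $U$ of the closure of this image. For $[\phi]\in U_D$, the set $S(\phi,D,\epsilon)$ has at most $B$ elements, and it contains every preperiodic point of degree at most $D$. If $z$ has degree at most $D$ and is not preperiodic, one of the distinct points $z,\phi(z),\dots,\phi^B(z)$ lies outside this set. So $d^B\hh_\phi(z)>\epsilon\,\hmin(\phi)$, which proves [C].
\end{proof}

\subsection{An Example: The Failure of Finiteness}
The hypersurface in Theorem~\ref{thm:crit} cannot be replaced by a finite set.

\begin{ex}
Let $K=k(t)$, and let $\phi$ be the extension of $(x,y)\mapsto(x^2,y^2+t)$ to $\PP^2$. The line $y=0$ is critical. Its pushforward by $\phi^m$ is $2^m$ times a line $y=a_m(t)$, where $\deg a_m=2^{m-1}$. So it has canonical height $\frac12$, and $\hcrit(\phi)>0$. On the line at infinity, however, $\phi$ is the squaring map, which has infinitely many $K$-rational preperiodic points.
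\end{ex}

\section{Genus and Gonality of Small Points}\label{sect:genus}

\begin{proof}[Proof of Theorem~\ref{thm:genus}]
Assume (2). Form the limit field with $K_\nu=K$, $H_\nu=1$ and $\partial_\nu=d/dt$ for a fixed $t$. Let $\Sigma$ consist of the points $(z_\nu)$ such that $\lim\hh(z_\nu)=0$ and $z_\nu$ is defined over a finite extension $L_\nu/K$ with $g(L_\nu)\leq c[L_\nu:K]$. This set is mapped into itself by $\phi$, and it is Zariski dense by (2). By Lemma~\ref{lem:deriv}(B), it lies in $\PP^N(\KK)$ and the derivatives have bounded height on it. Theorem~\ref{thm:limit} gives (1).

Assume (1), and fix a hypersurface $W$ and an integer $m\geq1$. Call a place $v$ of $K$ good if $c_v=0$, and bad otherwise. The Jacobian determinant of $\Phi^m$ is an equation for $R_{\phi^m}$. Let $J$ be its norm under $\Phi^m$, and put $M=d^{(N+1)m}$. Then $J$ is an equation for $d^m\phi^m_*R_{\phi^m}$, which has canonical height $0$. So $h(J)\leq CMh(\phi)$ by (\ref{eq:div}). At a good place the reduction of $\Phi^m$ is finite and separable, and therefore $\|J\|_v=1$.

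Choose $w\in k^{N+1}$ with $J(w)\neq0$ and $[w]\notin\phi^m(W)$. The algebra $K[X_0,\dots,X_N]/(\Phi^m-w)$ is a product of fields $L$, of total degree $M$. At a good place, the same equations define a finite flat complete intersection over the valuation ring. Its discriminant is the norm of the Jacobian, namely $J(w)$, up to a unit. By the product formula,
\[
\sum_{v\textrm{ good}}\ord_vJ(w)=\sum_{v\textrm{ bad}}\log|J(w)|_v\leq\sum_{v\textrm{ bad}}\log\|J\|_v=h(J)\leq CMh(\phi)\ .
\]
Ramification is tame, so each of the finitely many bad places contributes at most $M$ to the discriminants of the fields $L$. By the Riemann--Hurwitz formula, $\sum_L(2g(L)-2)\leq c'M$, where $c'$ depends only on $K$ and $\phi$. Hence some $L$ satisfies $2g(L)-2\leq c'[L:K]$. The corresponding point $z\in\phi^{-m}([w])$ has $K(z)\subseteq L$, so $2g(K(z))-2\leq c'[K(z):K]$ as well. Moreover $z\notin W$, and $\hh(z)=d^{-m}\hh([w])\leq Cd^{-m}h(\phi)$. As $W$ and $m$ are arbitrary, (2) holds.

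For the last assertion, let $\hh(z)\leq1$ and $L=K(z)$, and suppose that $[L:k(t')]\leq D$ for some $t'\in L$. The field $L$ is generated over $k$ by fixed generators of $K$ together with affine coordinates of $z$, and all of these have bounded height. So a general $k$-linear combination $x$ of them has bounded height and satisfies $L=k(t',x)$. The genus bound for curves in $\PP^1\times\PP^1$ gives $g(L)\leq D\,[L:K]\,h(x)$. Thus $g(L)\leq c[L:K]$ with $c$ independent of $z$. If $\hcrit(\phi)>0$, then (2) fails for this $c$, which is the assertion.
\end{proof}

\end{document}
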